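# Empirical Measures, Geodesic Lengths, and Integer Relations in First-Passage Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every subcritical i.i.d. weight distribution on $\mathbb Z^d$ and every direction, we decide whether the empirical measure of the positive edge-weights along geodesics converges. Bates answered this question of Hoffman for dense families of distributions. We show that convergence holds precisely when the positive atoms are linearly independent over $\mathbb Q$, apart from directions governed by the percolation cone, where it is automatic. The criterion follows from a more general theorem: the weight distribution of every minimizer in Bates's variational formula is a limit along exact geodesics. Hence the shortest and the longest geodesic lengths obey laws of large numbers, in particular for subcritical Bernoulli weights. No moment or regularity assumption is made.

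## Outline of Manuscript

Two things could prevent the weights along long geodesics from having a limiting distribution. One is an exact tie between routes carrying different weights. The other is the coexistence of two kinds of paths that have the same asymptotic speed for no local reason. We prove that the second never happens, and we identify when the first does. The quickest entry to the results is Section 1.2.

**Chapter 1** (*Introduction: Definitions and Main Questions*) contains the statements.

- Theorem 1.2: geodesics attain every limit that the variational formula permits.
- Theorem 1.3: a necessary and sufficient condition for convergence.
- Corollary 1.4: the extreme geodesic lengths converge after scaling.
- Theorem 1.5: the limit shape is strictly convex away from the percolation cone.

**Chapter 2** (*Standard Estimates and Truncation*) collects tools and removes heavy tails.

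**Chapter 3** (*A Polynomial Bound on the Lower Tail*) shows that the weights along a geodesic cannot be too rigid. The core is a deterministic statement, Theorem 3.2.

**Chapters 4 and 5** (*Passage Times near the Axis*; *Construction of the Scales*) find scales at which unusually fast paths save more time than it costs to reach them.

**Chapters 6 and 7** (*Coalescence of Near-Geodesics*; *Proofs of Main Theorems*) show that any two families of nearly optimal paths must share such fast paths, and deduce the theorems.

## Chapter 1. Introduction: Definitions and Main Questions

### 1.1. The model and its time constant

Let $d\ge2$, and give the edges of $\mathbb Z^d$ i.i.d. weights $\tau_e\in[0,\infty)$ with law $\mathcal L$. A path $\gamma$ has $|\gamma|$ edges and passage time $T(\gamma)=\sum_{e\in\gamma}\tau_e$. Let $T(x,y)$ be the least passage time from $x$ to $y$, and $\mathrm{Geo}(x,y)$ the set of self-avoiding minimizers. Points of $\mathbb R^d$ are rounded down to $\mathbb Z^d$.

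We assume throughout that
$$\mathcal L(\{0\})<p_c(\mathbb Z^d).$$
Otherwise the empirical measures converge to $\delta_0$ [5, Thm. 1.6]. Under this assumption geodesics exist, and $T(0,nv)/n$ converges in probability to a norm $\mu(v)$ [16]. Its unit ball is the *limit shape*.

Fix a unit vector $\xi$. Let $\mathfrak b$ be the essential infimum of $\mathcal L$, and put
$$\mathcal C=\{v:\mu(v)=\mathfrak b\|v\|_1=1\}.$$
This set marks the percolation cone of Durrett and Liggett [12]. It is empty unless $\mathfrak b>0$ and $\mathcal L(\{\mathfrak b\})$ is at least the oriented percolation threshold [7]. Call $\xi$ *degenerate* if $\xi/\mu(\xi)$ lies in the convex hull of $\mathcal C$.

### 1.2. Empirical measures along geodesics

For $\gamma\in\mathrm{Geo}(0,n\xi)$, let $\nu_\gamma=n^{-1}\sum_{e\in\gamma}\delta_{\tau_e}$. For a measure $\nu$, let $\hat\nu^+$ be its restriction to $(0,\infty)$, normalized to have mass one. Hoffman's question, in the form of [5, Question 1.8], is the following.

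**Question 1.1.** Is there a deterministic measure to which, almost surely, $\hat\nu^+_{\gamma_n}$ converges weakly for every choice of $\gamma_n\in\mathrm{Geo}(0,n\xi)$?

Write $\tau_e=\tau(U_e)$ with $U_e$ uniform on $[0,1]$, and $\langle f,\sigma\rangle=\int f\,d\sigma$.

**Theorem A** (Bates [5, Thms. 2.1, 2.3, Props. 3.3, 5.4]). *There is a deterministic set $\mathcal R^\xi$ of finite, absolutely continuous measures on $[0,1]$, not depending on $\tau$, with the following properties.*

(a) *$\mu(\xi)=\min_{\sigma\in\mathcal R^\xi}\langle\tau,\sigma\rangle$. After a sufficiently small $L^\infty$ perturbation of $\tau$, of either sign, the time constant still exists, is positive, and obeys this formula.*

(b) *Let $\mathcal K$ be the set of pushforwards under $\tau$ of the minimizers. Almost surely, every sequence of geodesics from $0$ to $n\xi$, $n\to\infty$, has a subsequence along which $\nu_\gamma\Rightarrow\nu$ and $\hat\nu_\gamma^+\Rightarrow\hat\nu^+$ for some $\nu\in\mathcal K$. The same holds for initial segments of $\xi$-directed infinite geodesics.*

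(c) *Almost surely, deleting $o(n)$ suitable edges from the ends of any $\gamma\in\mathrm{Geo}(0,n\xi)$ leaves passage time $n\mu(\xi)+o(n)$.*

By generic differentiability of concave functions, Bates deduced a positive answer for dense families of laws. That method does not decide the question for a given law. Martin, Sly and Zhang [20] treated the exactly solvable exponential last-passage model. In the negative direction, Krishnan, Rassoul-Agha and Seppäläinen [19] showed that certain relations between atoms prevent convergence.

Our first result is the converse of Theorem A(b). At the level of edge-weights, it settles the problem raised in [5, Rmk. 2.4].

**Theorem 1.2.** *The set $\mathcal K$ is convex and weakly compact. Almost surely, for every $\nu\in\mathcal K$ there are $\gamma_n\in\mathrm{Geo}(0,n\xi)$ with $\nu_{\gamma_n}\Rightarrow\nu$ as $n\to\infty$.*

**Theorem 1.3.** *The answer to Question 1.1 is yes if and only if the positive atoms of $\mathcal L$ are linearly independent over $\mathbb Q$ or $\xi$ is degenerate. In either case, all $\xi$-directed infinite geodesics have the same limit.*

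The first condition includes every law with at most one positive atom. For finitely supported laws, the theorem identifies the exceptional null set in [5, Thm. 1.11].

### 1.3. Lengths of geodesics

Let $\underline N_n$ and $\overline N_n$ be the least and greatest lengths in $\mathrm{Geo}(0,n\xi)$. The argument of Hammersley and Welsh [13] gives their scaled convergence after all but countably many shifts of the weights; see [5, Thm. 1.25]. Steele and Zhang [22] showed that its differentiability hypothesis can fail for Bernoulli weights. Zhang [23] proved convergence of $\underline N_n/n$ when the atom at zero is supercritical. The subcritical case is listed as open in [5, Example 1.18].

**Corollary 1.4.** *Almost surely,*
$$\underline N_n/n\to\min_{\nu\in\mathcal K}\langle1,\nu\rangle,\qquad \overline N_n/n\to\max_{\nu\in\mathcal K}\langle1,\nu\rangle.$$

### 1.4. The limit shape, and sources of the method

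The proof requires us to exclude flat faces.

**Theorem 1.5.** *If $\xi$ is not degenerate, then $\xi/\mu(\xi)$ is an extreme point of the limit shape. In particular, the shape is strictly convex when $\mathcal C=\varnothing$.*

Strict convexity for planar exponential weights appears in a 2026 manuscript of OpenAI [21], and planar extensions have since been announced. Its differentiability argument, a multiscale path count using the BK inequality, was adapted to last-passage percolation in [15]. We use no result from these papers.

Several of our devices are older. Splitting weights into high and low values is used for fluctuation bounds in [11]. Skeletons of good increments are due to Alexander [3], and the layer argument in Section 4.3 is in the spirit of Chayes [9]. The resampling arguments descend from van den Berg and Kesten [7]. Penalized geodesics come from Andjel and Vares [4] and Jacquet [14].

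## Chapter 2. Standard Estimates and Truncation

Constants $C,c>0$ may depend on $d,\mathcal L,\xi$. They never depend on a length scale or a truncation level. Paths are self-avoiding unless formed by concatenation. A sequence of events is *negligible* if its probabilities decay faster than every power of the index. We use Harris's inequality and the following facts.

**(K)** [16, Prop. 5.8]. With probability at least $1-Ce^{-cm}$, every path from $0$ with at least $m$ edges has $\sum(\tau_e\wedge1)\ge c|\gamma|$. In particular, sizes of zero-weight clusters have negligible tails.

**(BK)** [6; 2, Thm. 2.3]. Take finitely many families of paths, and let each path cost its passage time plus a deterministic constant. The least total cost of edge-disjoint representatives stochastically dominates the sum of independent copies of the separate minima. We also use the usual inequality for disjoint occurrence.

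The next lemma is a lattice animal bound of the type in [10].

**Lemma 2.1.** *Suppose each vertex is bad with probability at most $q$, according to the weights within distance $m$ of it. Outside an event negligible in $n$, every path from $0$ with at most $n$ edges has at most $Cm^dq^{1/d}n$ bad vertices.*

*Proof.* Split $\mathbb Z^d$ into $Cm^d$ classes of independent vertices. At most $(Cn/j)^{dj}$ ordered $j$-tuples can lie along such a path. A tuple within one class is entirely bad with probability at most $q^j$. Take $j=\lceil C'q^{1/d}n\rceil$. ∎

Let $T^B$ and $\mu^B$ refer to the weights $\tau_e\wedge B$. For related truncation estimates, see [8].

**Lemma 2.2.** *For large $B$,*
$$0\le\mu(v)-\mu^B(v)\le Ce^{-cB}|v|,\qquad \|T^B(0,v)\|_{L^p}\le C_p(|v|+B).$$

*Proof.* Fix a large $t_0$, and color a vertex black if some incident weight exceeds $t_0$. The exterior boundary of a black $*$-cluster of size $k$ is white, connected, and of size at most $3^dk$ [16, Lem. 2.23]. With probability bounded below, $0$ and $nv$ lie on infinite white paths. On that event, bypass each edge of weight above $B$ on a $T^B$-geodesic, using the boundary of its cluster. A bypass costs at most $B$ unless $k>k_B:=B/(3^dt_0)$.

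By (K) the geodesic has at most $Cn$ edges, where we take $|v|=1$. The probability that such a path meets clusters larger than $k_B$ with total size $K$ is at most
$$\sum_{j\le K/k_B}(Cn/j)^{dj}\,2^Ke^{-3K},$$
provided $t_0$ is large. Summed over $K\ge ne^{-k_B/2d}$, this tends to zero. The first claim follows.

For the second claim, the passage time between the shells of $0$ and $v$ has $L^p$ norm at most $C_p(1+|v|)$, and shell radii have exponential tails [5, Prop. 5.1(a) and Sec. 5.2]. Each step needed to reach a shell costs at most $B$. ∎

Combining Lemma 2.2 with concentration for bounded weights [17] gives the following, for $T$ and for each $T^B$.

**(LD)** For $\varepsilon>0$, it is negligible in $n$ that $T(0,v)<\mu(v)-\varepsilon n$ for some $|v|\le n$.

**Lemma 2.3.** *Let $\mathcal U\subset\mathbb R^d$ be finite, $b_0\ge0$, and $b:\mathcal U\to[-b_0,\infty)$. Suppose that for arbitrarily large $n$ there is a list of at most $\kappa n$ elements of $\mathcal U$ with $\sum u_i=nv+o(n)$ and $\sum b(u_i)\le n\beta+o(n)$. Then for each $t>0$ there is a list of at most $\kappa t$ elements with*
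$$\Big\|\sum u_i-tv\Big\|\le(d+2)\max_{\mathcal U}\|u\|,\qquad\sum b(u_i)\le t\beta+(d+2)b_0 .$$

*Proof.* Pass to limiting frequencies. By Carathéodory's theorem, applied to the vectors $(u,b(u),1)$, at most $d+2$ of them need be nonzero. Multiply by $t$ and round down. ∎

Finally, for $s\ge1$ define
$$\alpha_s(v)=-\lim_{n\to\infty}\frac sn\log\mathbb E e^{-T(0,nv)/s}.$$
By Harris's inequality and (K), the limit exists and is a norm with $c|v|\le\alpha_s(v)\le\mu(v)$. It is nondecreasing and continuous in $s$ by Hölder's inequality. For lattice points,
$$\mathbb Ee^{-T(x,y)/s}\le e^{-\alpha_s(y-x)/s}.\tag{2.1}$$

Chapters 3, 5 and 6 assume the following condition. We show in Section 7.3 that it is equivalent to nondegeneracy.

**(N)** Some $\nu\in\mathcal K$ gives positive mass to $(\mathfrak b,\infty)$.

## Chapter 3. A Polynomial Bound on the Lower Tail

### 3.1. Notation and statements

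**Proposition 3.1.** *There is $C_*$ such that $\mu(\xi)-\alpha_s(\xi)\ge s^{-C_*}$ for all large $s$.*

Identify an element of $\{0,1\}^k$ with its partial sums $(S_t)$. An *interval system* is a nonempty set $\mathcal D\subset\{0,1\}^k$ defined by inequalities $S_b-S_a\le c_{ab}$, $a<b$, with integer bounds. Give $\mathcal D$ the uniform measure. Let $\mathcal D^z$ be the product of its projections to the first $z$ and the last $k-z$ coordinates.

**Theorem 3.2.** *Given $c_0,C_0>0$, there are an integer $K$ and $\varepsilon>0$ such that, for large $J$ and $k=K^J$, no interval system satisfies all of*
$$\mathbb ES_k\ge c_0k,\qquad\max_z|\mathcal D^z|\le k^{C_0}|\mathcal D|,\qquad\max_t\operatorname{Var}S_t\le k^{\varepsilon}.$$

The idea is to create a drop in $S$ at a chosen location, at polynomial cost. A small fraction of this drop costs much less and still reveals its location. There are too many locations for this to be possible.

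### 3.2. Proof of Theorem 3.2

Regard partial sums modulo constants. After any integer vertical shifts, the pointwise minimum, maximum and rounded midpoints of two elements of $\mathcal D$ lie in $\mathcal D$. For finite subsets of an integer lattice we have
$$|\mathcal A||\mathcal A'|\le|\mathcal A\wedge\mathcal A'|\,|\mathcal A\vee\mathcal A'|,\qquad|\mathcal A||\mathcal A'|\le\Big|\Big\lfloor\tfrac{\mathcal A+\mathcal A'}2\Big\rfloor\Big|\,\Big|\Big\lceil\tfrac{\mathcal A+\mathcal A'}2\Big\rceil\Big|.\tag{3.1}$$
The first inequality is that of Ahlswede and Daykin [1]. The second follows from Klartag and Lehec [18, Thm. 1.4] by induction on the dimension.

In particular, each increment $V=S_b-S_a$ is log-concave. Hence, for positive integers $h$,
$$\|V-\mathbb EV\|_4\le C(1+\|V-\mathbb EV\|_2),\qquad\mathbb P(V<h)\le h/\mathbb EV.\tag{3.2}$$
The last bound uses $\mathbb P(V\ge jh)\le\mathbb P(V\ge h)^j$.

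Suppose the three conditions hold. In this proof $C,c,\theta$ depend only on $c_0,C_0$. We choose $K$, then $q$, then $h$ and $\eta^{-1}$, then $m$, and finally $\varepsilon^{-1}$, each sufficiently large. Put $f(t)=S_t-\mathbb ES_t\in L^2(\mathcal D)$.

*Step 1: reference levels.* A *window* at level $j\in\{1,\dots,J\}$ is a $K$-adic subinterval of $\{1,\dots,k\}$ of length $K^j$. It has $K$ children. For a window $W$, let $\rho$ be the least element of $\{h,2h,4h,\dots\}$ such that some $L^2$ ball of radius $\rho$, with center $x_W$ say, contains $f(t)$ for at least a fraction $c_1:=c_0/100$ of the $t\in W$.

Let $\langle\cdot\rangle_0$ and $\langle\cdot\rangle_i$ denote averages over $W$ and over its $i$th child, with weights proportional to $\exp(-\|f(t)-x_W\|^2/\rho^2)$. Put $R_i=\langle f\rangle_i$, an affine function of $S$. Call $W$ *calm* if
$$\|R_i-R_0\|\le\eta\rho\quad\text{and}\quad\big\langle\|f-R_0\|\big\rangle_i\le C\rho\qquad\text{for all }i.$$

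We claim that the window containing $z$ is calm for all but a fraction $c_1$ of the pairs ($z$, level). The Gaussian kernel $\exp(-\|x-y\|^2/\rho^2)$ is an inner product of unit vectors $\phi_\rho(x),\phi_\rho(y)$ in a Hilbert space. For uniform $z$, the unweighted averages of $\phi_\rho\circ f$ over the windows containing $z$ form a martingale bounded by one. Only $C\varepsilon J\log K$ values of $\rho$ occur. Summing squared increments, we see that for most pairs the $K+1$ functions
$$x\mapsto\operatorname{avg}_t\exp(-\|f(t)-x\|^2/\rho^2),$$
taken over $W$ and its children, agree uniformly to within any prescribed $\eta'$.

Their Hessians are bounded by $2/\rho^2$, so their gradients agree to within $C\sqrt{\eta'}/\rho$. At $x_W$ their values are at least $c_1/3$, and $R_i-x_W$ equals $\rho^2/2$ times the logarithmic gradient. This proves the claim.

For $z\in W$, put $A=\max(h,\|f(z)-R_0\|)$. Minimality of $\rho$ gives $A\ge\rho/2$ for all but a fraction $c_1$ of the $z\in W$. Call the level *good for $z$* if $W$ is calm, $A\ge\rho/2$, and $[z,z+m]$ lies in one child that is neither the first nor the last. By Markov's inequality there is a set $Z$ of at least $c_0k/4$ points, each having $J/3$ good levels and satisfying $\mathbb E(S_{z+m}-S_z)\ge c_0m/2$.

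*Step 2: a drop at $z\in Z$.* At a good level, put $\Xi=R_0-f(z)$. Call $S$ *tame* there if
$$|\Xi|\le CA,\quad\frac1K\sum_{i\ge1}\big\langle|f-f(z)|\big\rangle_i\le CA,\quad\max_i|R_i-R_0|\le\frac A8,\quad S_{z+m}-S_z\ge h.$$
We can make this as likely as we wish. If $A>h$, then $\|\Xi\|_2=A$, and $\|\Xi\|_4\le CA$ by (3.2). So for independent $S,S'$, the Paley–Zygmund inequality shows that with probability at least $c$ both are tame, and either $A=h$ or $|\Xi(S)-\Xi(S')|\ge A$.

With probability at least $c$, this happens at $\theta J$ levels. Apply the pigeonhole principle to the set of these levels, and to the values of $\Xi$ up to precision $A/8$. We obtain $\theta J$ *marked* levels and sets $\mathcal A,\mathcal A'$ with $|\mathcal A||\mathcal A'|\ge C^{-J}|\mathcal D|^2$. At each marked level all their elements are tame, and either $A=h$ or the values of $\Xi$ on the two sets are separated by $3A/4$.

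Apply the first inequality in (3.1) to the coordinates $|S_t-S_z|$. Normalize $S_z=S'_z=0$. The meet is $\max(S,S')$ to the left of $z$ and $\min(S,S')$ to the right. It lies in $\mathcal D$, because its increments across $z$ are at most those of $S$. The join lies in $\mathcal D^z$.

Now delete from each meet its first $h$ ones after $z$. This map stays in $\mathcal D$ and is at most $2^m$-to-one. We obtain $\mathcal Y\subset\mathcal D$ with $|\mathcal Y|\ge k^{-C_0-1}|\mathcal D|$. At each marked level, if $z$ lies in child $i$, every element of $\mathcal Y$ satisfies
$$\min_{1\le j<i}R_j-\max_{j>i}R_j\ge\frac A2,\qquad\operatorname{osc}:=\min_{x\in\mathbb R}\frac1K\sum_{j\ge1}|R_j-x|\le CA.\tag{3.3}$$

*Step 3: a fraction of the drop.* Let $\mathcal G$ be the set on which the sum over marked levels of $\max_i|R_i-R_0|/A$ is at most $4K\eta J$. It has probability at least $1/2$, and the same bound holds on its convex hull. Replace $\mathcal Y$ by the larger of its two sets of rounded midpoints with $\mathcal G$, and do this $q$ times. By (3.1), the resulting set $\mathcal Y_z\subset\mathcal D$ has probability at least $\frac12k^{-(C_0+1)2^{-q}}$.

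Each element of $\mathcal Y_z$ is within sup distance one of $2^{-q}Y+(1-2^{-q})\bar S$, for some $Y\in\mathcal Y$ and $\bar S\in\operatorname{conv}\mathcal G$. At half the marked levels, $\bar S$ has $\max_i|R_i-R_0|\le2^{-q}A/16$. Also $2^{-q}h\ge16$. At these levels (3.3) gives
$$\min_{1\le j<i}R_j-\max_{j>i}R_j>c\cdot\operatorname{osc},\tag{3.4}$$
with $c$ independent of $K$ and $q$.

*Step 4: counting.* Fix $S$ and a window. If the indices $i_1<\dots<i_p$ satisfy (3.4), then $R_{i_1},R_{i_3},\dots$ decrease by more than $c\cdot\operatorname{osc}$ at each step. This forces $p\le C\sqrt K$. So the fraction of $z$ satisfying (3.4) at $\theta J/2$ levels is at most
$$2^J(C/\sqrt K)^{\theta J/2}\le k^{-\theta/8}.$$
Summing $\mathbb P(\mathcal Y_z)$ over $Z$ now gives $(c_0/8)k^{-(C_0+1)2^{-q}}\le k^{-\theta/8}$. This is false for large $q$ and $J$. ∎

### 3.3. Proof of Proposition 3.1

Let $k=K^J$ and $s=k^{\varepsilon/5}$, with $K,\varepsilon$ from Theorem 3.2. The constants $c_0,C_0$ produced below do not depend on them. By monotonicity in $s$, it suffices to contradict $\mu(\xi)-\alpha_s(\xi)\le k^{-2}$ for large $J$. Choose a linear functional $\ell\le\alpha_s$ with equality at $\xi$.

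*Creating two atoms.* Take a minimizer $\sigma$ as in (N). By the pigeonhole principle there are $A_0,A_1\subset[0,1]$, of equal Lebesgue measure $c/k$, with these properties:

- $\tau$ varies by at most $1/k$ on each set;
- $\inf_{A_1}\tau-\sup_{A_0}\tau\ge c$;
- $\sigma(A_0)\le C/k$ and $\sigma(A_1)\ge c'/k$.

Define $\tilde\tau=\sup_{A_0}\tau+1/k$ on $A_0$, $\tilde\tau=\inf_{A_1}\tau-C'/k$ on $A_1$, and $\tilde\tau=\tau$ elsewhere. For large $C'$, Theorem A(a) gives $\tilde\mu(\xi)\le\mu(\xi)-c/k^2$. Call an edge *binary*, of type $0$ or $1$, if $U_e$ lies in $A_0$ or $A_1$.

Break ties between $\tilde\tau$-geodesics by deterministic, positive, rationally independent secondary weights. Call the selected paths *canonical*. The *excess* of a path from $x$ to $y$ is $\tilde T-\ell(y-x)$. On paths with at most $k$ binary edges, $|\tilde T-T|\le C$.

Let $\Gamma$ be the canonical path from $0$ to $n\xi$, with $N_i$ edges of type $i$. With probability tending to one as $n\to\infty$, we have $|\Gamma|\le Cn$ and
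$$n\mu(\xi)-o(n)\le T(\Gamma)\le\tilde T(\Gamma)+(CN_1-N_0)/k.$$
Hence $CN_1\ge N_0+cn/k$.

Cut $\Gamma$ into $w\ge cn/k^2$ arcs with $k$ binary edges each, and one remainder. A fraction $c$ of the arcs have length at most $Ck^2$ and at least $ck$ edges of type $1$. The total excess is at most $n/k^2\le Cw$.

Cut the arcs further into at most $Cw$ pieces of length at most $k^2$. By (2.1), (BK) and a union bound over the endpoints, the negative parts of their excesses sum to at most $Cws\log k$. Therefore $cw$ of the arcs just described also have excess at most $s^2$.

Each such arc is canonical within the box of radius $k^3$ about its initial vertex. By Lemma 2.1, some vertex $o$ starts a path with all these properties with probability at least $k^{-C}$.

*Conditioning on the path.* Let $\gamma$ be a path from $o$ in that box. Reveal everything about $\tilde\tau$ except the types of the binary edges of $\gamma$, and suppose there are exactly $k$ of them. These types are uniform. Let $\mathcal D$ be the set of assignments for which $\gamma$ is canonical in the box and has excess at most $s^2$.

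If nonempty, $\mathcal D$ is an interval system. Indeed, $\gamma$ is canonical exactly when each of its subpaths beats every detour that is edge-disjoint from $\gamma$.

For an assignment in $\mathcal D^z$, both halves of $\gamma$ are canonical. To see this, set the other half's types to $0$, which gives an element of $\mathcal D$. Raising them again cannot hurt the half under consideration. In any environment, at most $k^C$ paths from $o$ are concatenations of two canonical paths in the box.

Let $\mathcal D^+\subset\mathcal D$ be the set where $S_k\ge ck$. Let $\mathcal D^-\subset\mathcal D$ be the set where some subpath has excess below $-s^2$. Summing over $\gamma$ and averaging over the revealed data gives
$$\sum_\gamma\mathbb E\frac{|\mathcal D^+|}{2^k}\ge k^{-C},\qquad\sum_{\gamma,z}\mathbb E\frac{|\mathcal D^z|}{2^k}\le k^C,\qquad\sum_\gamma\mathbb E\frac{|\mathcal D^-|}{2^k}\le k^Ce^{-s}.$$
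So some realization has $|\mathcal D^+|>k^{-C_0}\sum_z|\mathcal D^z|+e^{s/2}|\mathcal D^-|$.

Off $\mathcal D^-$, every initial segment of $\gamma$ has excess in $[-s^2,2s^2]$. Thus each $S_t$ is within $Cs^2$ of a constant there. Hence $\operatorname{Var}S_t\le k^\varepsilon$ and $\mathbb ES_k\ge c_0k$, contradicting Theorem 3.2. ∎

## Chapter 4. Passage Times near the Axis

In Chapters 4–6, the symbols $T,\mu,\alpha_s$ refer to the weights $\tau_e\wedge B$, with $B$ large. We write $T^\infty,\mu^\infty$ for the original quantities.

### 4.1. Notation and statement of the key bound

**Definition 4.1.** Fix $\chi\in(0,1/2)$ and $\beta\in\mathbb R$. A *gauge* is a function $r\mapsto s_r$ on an interval starting at $1$ such that $s_1\ge B$, $s_r/r^\chi$ is nondecreasing, $g_r:=s_r/r$ is nonincreasing, and
$$0\le\beta-\alpha^r(\xi)\le g_r,\qquad\text{where }\alpha^r:=\alpha_{s_r}.$$

Constants may now depend on $\chi$. We know nothing about curvature, so we let $\alpha^r$ determine the geometry at scale $r$. Let $\Pi_r$ be the convex body of linear functionals $\ell\le\alpha^r$ with $\ell(\xi)\ge\beta-2g_r$. Let $\ell_r$ be its centroid, and set
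$$\|v\|_r=g_r^{-1}\max_{\ell,\ell'\in\Pi_r}(\ell-\ell')(v).$$

**Lemma 4.2.**

(a) *$\|\xi\|_r\le2$, and $c|v|/(1+g_r)\le\|v\|_r\le C|v|/g_r$.*

(b) *$\alpha^r(v)\ge\ell_r(v)+g_r\|v\|_r/(d+1)$.*

(c) *If $v=t\xi+w$ and $\|w\|_r\le t$, then $\alpha^r(v)\le\ell_r(v)+g_r\|v\|_r$.*

(d) *If $r\le R$, then $\|v\|_r\le2\|v\|_R$ and $|(\ell_r-\ell_R)(v)|\le3g_r\|v\|_R$.*

*Proof.* Let $\ell^0$ support $\alpha^r$ at $\xi$. If $\ell\le\alpha^r$ and $(\ell^0-\ell)(\xi)\le ag_r$ with $a\ge1$, then $\ell^0+(\ell-\ell^0)/a\in\Pi_r$. Taking $a=1+C/g_r$ gives the lower bound in (a). The other bounds in (a) are immediate.

For (c), the same observation shows that each $\ell\le\alpha^r$ either lies in $\Pi_r$ or has $\ell(v)\le\ell^0(v)$. For (d), apply it at scale $R$ to the elements of $\Pi_r$, with $a=2g_r/g_R$. Part (b) holds because the centroid divides each width in a ratio of at most $d:1$. ∎

Define the *excess* $X(x,y)=X_r(x,y)=T(x,y)-\ell_r(y-x)$. Define it likewise for paths, and between sets by taking the infimum. Let $\mathbf B(z,t)$ be the $\|\cdot\|_r$-ball of radius $t$ about $z$. By (2.1),
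$$\mathbb Ee^{-X(x,y)/s_r}\le Ce^{-\|y-x\|_r/((d+1)r)},\qquad\mathbb Ee^{-\Theta X(x,y)/s_r}\le C_\Theta e^{C_\Theta\|y-x\|_r/r}.\tag{4.1}$$
The second bound holds for $1\le\Theta\le s_r/s_1$. To obtain it, use Lemma 4.2(d) at the scale $r'$ with $s_{r'}=s_r/\Theta$, where $g_{r'}\le\Theta^{1/\chi}g_r$.

Put $p=4d/\chi$ and
$$m_r=s_r^{-1}\sup\Big\{\big\|(T(x,x+v)-\alpha^r(v))_+\big\|_{L^p}:\ x\in\mathbb R^d,\ \|v-r\xi\|_r\le r/4\Big\}.$$
Lemma 2.2 gives $m_r\le C(1+1/g_r)$.

**Proposition 4.3.** *For every gauge, $\sup_rm_r\le C$.*

### 4.2. From points to balls

**Lemma 4.4.** *Suppose $g_r\le1$, $M\ge1$, and $m_t\le M$ for all $t\le r$.*

(a) *If $t\ge1$ and $\|v-t\xi\|_r\le t/8$, then $\|X(x,x+v)_+\|_{L^p}\le CM\big((t/r)^\chi+t/r\big)s_r$.*

(b) *For $\rho\ge1/r$, the variable*
$$U(z,\rho)=\sup_{x\in\mathbf B(z,\rho r)}\max\big\{0,\ X(z-24\rho r\xi,x),\ X(x,z+24\rho r\xi)\big\}$$
*has $L^p$ norm at most $CM(\rho^\chi+\rho)s_r$.*

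(c) *The bounds (4.1) hold for $X(\mathbf B(x,r),\mathbf B(y,r))$, with an extra factor $M^C$.*

*Proof.* For $t\le r$, part (a) follows from the definition of $m_t$, the inequality $\alpha^t\le\alpha^r$, and Lemma 4.2(c,d). For $t>r$, split $v$ into $\lceil t/r\rceil$ equal parts.

For (b), approximate $x$ by points $x_j$ from nets of mesh $2^{-j}\rho r$, starting with $x_0=z$. Join the points $x_j-24\cdot2^{-j}\rho r\xi$ in succession. Each step satisfies (a). The maximum over the $C2^{2dj}$ possible steps costs a factor $C2^{j\chi/2}$ in $L^p$, so the series converges. Stop when the mesh falls below one, and pay $CB\le C\rho^\chi s_r$ for the rest. The forward connection is symmetric.

For (c), cover both balls by balls of radius $\max(M^{-1/\chi}r,1)$. For these smaller balls, $\mathbb EU\le Cs_r$. By Harris's and Jensen's inequalities, attaching the two connections reduces an exponential moment by at most a constant factor. Apply (4.1) and sum over pairs of small balls. ∎

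### 4.3. Proof of Proposition 4.3

Let $M$ be the supremum of $m_r$ over a bounded interval. Suppose $M$ is large, and take $R$ with $m_R>M/2$. Then $g_R\le C/M$. Put
$$\rho=(\log M)^2,\quad J=\lceil\rho^2\rceil,\quad K=J^{2/\chi},\quad\varepsilon=K^{-1/\chi},\quad r=R/K,\quad s=s_r.$$
Then $g_r\le1$ and $s\ge M^{\chi/2}$, so lattice steps have norm less than $\varepsilon r$. We work at scale $r$. Assign each vertex to a *center* within $\varepsilon r$ of it, taken from a maximal $\varepsilon r$-separated set.

For centers with $\|z'-z\|_r\le2\rho r$, consider the paths from $\mathbf B(z,\varepsilon r)$ to $\mathbf B(z',\varepsilon r)$ inside $\mathbf B(z,2\rho r)$. Let $Y$ be their least excess. Let $\mathcal E$ be the event that on one of them, every subpath has excess at most $M^{1/2}s$. Call $(z,z')$ *cheap* if $\mathbb P(\mathcal E)\ge M^{-1/4}$.

*Step 1: cheap pairs are usually easy to join.* Let $\mathcal A_t$ be the set of vertices reachable from the first ball, inside $\mathbf B(z,2\rho r)$, by a walk whose initial segments all have excess at most $t$. The event $\{\mathcal A_t=A\}$ depends only on the edges touching $A$. Condition on it, and resample those edges. In the resulting environment $\mathcal E$ holds with probability at least $M^{-1/4}$.

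After its last visit to $A$, a witness of $\mathcal E$ uses only one resampled edge, whose true weight is at most $B$. So each increase of $t$ by $M^{1/2}s+CB$ reaches the second ball with conditional probability at least $M^{-1/4}$. Thus $\|Y_+\|_{L^p}\le CM^{3/4}s$. By Lemma 4.4(b), the vector $u=z'-z+48\varepsilon r\xi$ is *good*, in the sense that
$$\sup_x\|X(x,x+u)_+\|_{L^p}\le CMs/K.$$

*Step 2: fast paths have few pieces.* Cut a path from $0$ into pieces as follows. A piece starting with center $z$ ends at the first vertex whose center $z'$ has $\|z'-z\|_r\ge\rho r$ or makes $(z,z')$ not cheap. Looking at the preceding vertex shows that every piece has displacement within $C\varepsilon r$ of a good vector.

Let $G$ be the maximum of $-X(x,y)$ over $x,y\in\mathbf B(z,2\rho r)$. Lemma 4.4(c) gives $\mathbb Ee^{G/s}\le M^C$. We always have $Y\ge-G$, and off $\mathcal E$ we have $Y\ge M^{1/2}s-2G$. So for a small constant $\theta$, Hölder's inequality gives
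$$\mathbb Ee^{-\theta Y/s}\le2M^{-1/8}$$
whenever the pair is not cheap. For distant pairs the same bound follows from Lemma 4.4(c).

There are only $(\log M)^C$ choices for each successive center. By (BK),
$$\mathbb P(\text{some path from }0\text{ has more than }k\text{ pieces and excess}\le ys)\le M^Ce^{\theta y-k}.\tag{4.2}$$

*Step 3: conclusion.* Let $\|v-R\xi\|_R\le R/4$ and $v'=v-Jr\xi$. By Lemma 4.2(c) and (4.1), for large $n$ the variable $e^{-X_R(0,nv')/s_R}$ has mean at least $e^{-3n}$ and second moment at most $e^{Cn}$. The Paley–Zygmund inequality and Lemma 4.2(d) give
$$\mathbb P\big(X_r(0,nv')\le CKns\big)\ge e^{-Cn}.$$
Comparing with (4.2), we can write $[nv']$ as a sum of at most $CKn$ displacements of pieces.

By Lemma 2.3, $v$ is a sum of at most $CK$ good vectors and a vector $Jr\xi+w$, where $\|w\|_r\le C\rho r+CK\varepsilon r\le Jr/8$. Lemma 4.4(a) bounds the cost of this last vector. Since $\ell_r\le\alpha^R$,
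$$m_Rs_R\le CJMs\le CJK^{-\chi}Ms_R=CMs_R/J.$$
For large $M$ this contradicts $m_R>M/2$. ∎

### 4.4. Skeletons and assembly

From now on Lemma 4.4 holds with $M=C$. The *$\rho$-skeleton at scale $r$* cuts a path at its successive exits from balls of radius $\rho r$, each centered at the previous cut.

**Lemma 4.5.** *Assume $g_r\le1$.*

(a) *There is a constant $\rho_0$ such that for $\rho\ge\rho_0$, the probability that some path from $0$ has more than $k$ skeleton pieces and excess at most $ys_r$ is at most $C_\rho e^{y-c\rho k}$.*

(b) *Let $1/r\le\varepsilon\le1$ and $u_1,\dots,u_k\in\mathbb Z^d$. If $t'-t\ge C\big(r+k\varepsilon r+\|\sum u_i-t\xi\|_r\big)$, then*
$$X(0,t'\xi)\le\sum_iX_i+W.$$
*Here $X_i$ is a lattice translate of $X(\mathbf B(0,\varepsilon r),\mathbf B(u_i,\varepsilon r))$. The variable $W\ge0$ is increasing in the weights, and $\mathbb EW\le C\big(k\varepsilon^\chi s_r+(t'-t)g_r\big)$.*

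*Proof.* For (a), round the skeleton to an $r$-net and apply (BK) and Lemma 4.4(c). Each full piece contributes a factor $C\rho^de^{-\rho/(d+1)}$. For (b), lay the pairs of balls end to end with gaps $48\varepsilon r\xi$. Bridge the gaps by Lemma 4.4(b), and finish by Lemma 4.4(a). ∎

## Chapter 5. Construction of the Scales

### 5.1. Definition of the gauge

Fix $\chi>0$ with $3\chi(C_*+1)<1$, and let $\beta=\mu(\xi)$. Define
$$s(t)=\min\{s\ge1:t(\mu-\alpha_s)(\xi)\le s\},\qquad s_r=r^\chi\max\Big(B,\ \max_{1\le t\le r}s(t)t^{-\chi}\Big).$$
Since $s(t)$ increases and $s(t)/t$ decreases, this is a gauge. Call $r$ *tight* if $s_r=s(r)$. Then $(\mu-\alpha^r)(\xi)=g_r$. Off the closed set of tight scales, $s_r/r^\chi$ is locally constant.

**Lemma 5.1.** *For all $K,r\ge1$, we have $g_{Kr}\le CK^{-c}g_r$.*

*Proof.* It suffices to find a constant $A$ such that $g_{R/A}>(1+1/A)g_R$ at every tight $R\ge A$. Suppose this fails. We claim that $s'_t=s_R(t/AR)^{\chi/2}$ is a gauge on $[1,AR]$, with exponent $\chi/2$ and reference value $\beta'=\alpha^R(\xi)$.

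We have $s'_1\ge s_1$. Given $t$, take $r$ with $s_r=s'_t$. Then $t/AR\le(r/R)^2$ and $0\le\beta'-\alpha^r(\xi)\le g_r-g_R$. If $r\ge R/A$, the last quantity is at most $g_R/A\le s'_t/t$. If $r<R/A$, then $t\le r$, so it is at most $g_r\le s'_t/t$. This proves the claim.

Proposition 4.3 and subadditivity now give $AR\,\mu(\xi)\le AR\beta'+Cs_R$. By tightness this says $A\le C$, which is false for large $A$. ∎

Proposition 3.1 and Lemma 2.2 give $s(r)\ge r^{3\chi}$ for $C\le r\le e^{\sqrt B}$. Let $L=L(B)$ minimize $s_r/r^{2\chi}$ over $[B^{C'},e^{\sqrt B}]$, where $C'$ is a large constant. Then $L$ is polynomial in $B$, and both $g_L$ and $B/s_L$ tend to zero as $B\to\infty$.

For each fixed $K$ and large $B$, we have $s_{KL}\ge K^{2\chi}s_L$. The logarithmic slope of $s_r$ is $\chi$ off the tight set and at most one on it. Hence $L$ is tight, and
$$\text{the tight scales in }[L,KL]\text{ have logarithmic measure at least }\chi\log K.\tag{5.1}$$
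All scales below are bounded multiples of $L$, and $B$ is chosen after those multiples.

### 5.2. A gain at every tight scale

**Lemma 5.2.** *There is a constant integer $k_0$ such that, at every tight scale $r$,*
$$\mathbb P\big(T(0,k_0r\xi)\le k_0r\mu(\xi)-s_r\big)\ge c.$$

*Proof.* Write $s=s_r$ and
$$b(u)=-s\log\mathbb Ee^{-X(\mathbf B(0,r),\mathbf B(u,r))/s}\ \ge\ s(c\|u\|_r/r-C).$$
Expand $\mathbb Ee^{-X(0,n\xi)/s}$ over $\rho$-skeletons rounded to an $r$-net in $\mathbb Z^d$, and apply (BK). There are at most $C\rho^d$ choices per step. So some sequence of increments, with sum $n\xi+O(1)$, satisfies
$$\sum\big(b(u_i)-Cs\log\rho\big)\le n(\alpha^r-\ell_r)(\xi)+o(n).$$
For large $\rho$ it has at most $Cn/(\rho r)$ terms.

Apply Lemma 2.3 with $t=\rho^2r$. Then apply Lemma 4.5(b) with $\varepsilon=1$ and $t'=k_0r=t+O(\rho r)$. Harris's and Jensen's inequalities, together with tightness, give
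$$\mathbb E\exp\Big(\frac{t'\mu(\xi)-T(0,t'\xi)}s\Big)\ge\exp(\rho^2-C\rho\log\rho).$$
Fix $\rho$ so that this exceeds $2e$. The second moment is bounded by (4.1), and the Paley–Zygmund inequality finishes the proof. ∎

### 5.3. The balls become narrow

**Proposition 5.3.** *Given $K_0$ and $A$, let $r_0=K_0L$. For all large $K$, and then all large $B$,*
$$\min_{t\in\mathbb R}\|v-t\xi\|_{r_0}\le\|v\|_{Kr_0}/A\qquad\text{for every }v.$$

If this failed, each piece of a geodesic would have many independent parallel copies nearby. Its cost would then be available almost everywhere, which is incompatible with Lemma 5.2.

*Proof.* Suppose some $v$ with $\|v\|_{Kr_0}=1$ violates the bound. Then every line through $0$ is at $\|\cdot\|_{r_0}$-distance at least $c/A$ from $v$ or from $\xi$. Both vectors have norm at most $2$ at every scale in $[r_0,Kr_0]$. Choose $\delta,\varepsilon,\Theta^{-1},\eta,K^{-1}$ in this order, each sufficiently small.

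*Step 1: a geodesic lies in few thin tubes.* Let $\Gamma$ be a geodesic from $0$ to $n\xi$, with $n\to\infty$. By Lemma 4.5(a), its $\rho_0$-skeleton at a given scale $r$ has at most $Cn/r$ pieces, with probability tending to one.

Traverse the skeleton at scale $r_0$, spending time $r_0$ on each piece. This gives a curve of duration at most $Cn$ that is $C$-Lipschitz for a Euclidean norm comparable to $\|\cdot\|_{r_0}$. The derivatives of its dyadic interpolations form a martingale with squared $L^2$ norm at most $Cn$. So for $r\ge r_0/\eta$ outside $C(\eta)$ dyadic intervals, the derivatives at meshes of order $\eta r$ and $r/\eta$ differ by at most $\eta^7n$ in squared $L^2$ norm.

Cut the curve into blocks of the larger mesh. By Cauchy–Schwarz, at most $C\eta^4n/r$ blocks stray farther than $C\eta r$ from their chords. Subdivide those at the smaller mesh. This cuts $\Gamma$ into at most $C\eta n/r$ arcs, each inside a *tube*: the $C\eta r$-neighborhood of a segment of length at most $Cr/\eta$, in the norm $\|\cdot\|_{r_0}$.

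By (5.1), there is a tight $R\le Kr_0$ for which this holds with $r=\delta R$, with probability bounded below along a sequence of $n$. We work at this scale $r$, and write $s=s_r$.

*Step 2: a piece in a tube is rarely better than typical.* For $u\in\mathbb Z^d$, let $b(u)$ be the smaller of $s/\varepsilon$ and the lower $(1-\varepsilon)$-quantile of $X(\mathbf B(0,2\varepsilon r),\mathbf B(u,2\varepsilon r))$. Lemma 4.4(c) gives $b\ge-Cs$.

For $z\in\mathbb Z^d$ and $\|u\|_r\le Cr$, let $Y$ be the least excess from $\mathbf B(z,\varepsilon r)$ to $\mathbf B(z+u,\varepsilon r)$ inside a given tube. Translating along $v$ or $\xi$ gives $j\ge c\varepsilon/(A\eta)$ disjoint lattice translates of the tube, by vectors of norm at most $\varepsilon r$. By independence,
$$\big(1-\mathbb P(Y<b(u))\big)^j\ge\varepsilon.$$
So $\mathbb P(Y<b(u))\to0$ as $\eta\to0$. Cauchy–Schwarz and Lemma 4.4(c) then give $\mathbb Ee^{\Theta(b(u)-Y)/s}\le2$. Without the restriction to a tube, the bound is $C(\Theta,\varepsilon)$.

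Round the skeleton of $\Gamma$ at scale $r$ to an $\varepsilon r$-net in $\mathbb Z^d$, and let $u_i$ be the increments. Round the ends of the tubes to an $\eta r$-net for $\|\cdot\|_{r_0}$. The skeleton, the tubes and the assignment of pieces to tubes take at most $\varepsilon^{-Cn/r}$ values together. At most $C\eta n/r$ pieces straddle two arcs. By (BK) and Markov's inequality, we obtain for arbitrarily large $n$ a list of at most $Cn/r$ increments with
$$\sum u_i=n\xi+O(1),\qquad\sum b(u_i)\le n(\mu-\ell_r)(\xi)+2\varepsilon sn/r.$$

*Step 3: conclusion.* At most $C\varepsilon n/r$ increments have $b=s/\varepsilon$. Discard them, and apply Lemma 2.3 with $t=k_0R-Cr$. We get at most $C/\delta$ increments whose sum is within $Cr$ of $t\xi$, and for which $\sum b(u_i)\le t(\mu-\ell_r)(\xi)+Cs$.

Put $Z=T(0,k_0R\xi)-k_0R\mu(\xi)$. By Lemma 4.5(b), outside an event of probability $C\varepsilon/\delta$ we have $Z\le Cs+W$, where $\mathbb EW\le Cs$. Since $\|Z_+\|_{L^2}\le Cs_R$,
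$$\mathbb EZ_+\le C\big(\delta^\chi+\sqrt{\varepsilon/\delta}\big)s_R.$$
But $\mathbb EZ\ge-C$ by subadditivity, and $\mathbb EZ_-\ge cs_R$ by Lemma 5.2. This is a contradiction. ∎

**Corollary 5.4.** *Under (N), $\xi/\mu^\infty(\xi)$ is an extreme point of the limit shape.*

*Proof.* Suppose $\mu^\infty(\xi+w)+\mu^\infty(\xi-w)=2\mu^\infty(\xi)$, and let $R=KL$. For $\ell,\ell'\in\Pi_R$, Lemma 2.2 gives $\ell(\xi+w)+\ell'(\xi-w)\le2\mu(\xi)+2g_R$. Hence $\|w\|_R\le6$. Letting $A\to\infty$ in Proposition 5.3 shows that $w$ is parallel to $\xi$. ∎

## Chapter 6. Coalescence of Near-Geodesics

### 6.1. Statement of the result

Fix a bounded measurable $\psi$, and put $\psi(\pi)=\sum_{e\in\pi}\psi(\tau_e)$. Fix $a_1<a_2$. Given $m$ and $\eta$, consider a path $\pi$ with at most $m$ edges. Its *competitors* are the paths with the same endpoints and at most $m$ edges.

- Call $\pi$ *$1$-defective* if a competitor has smaller $T^\infty$, or if $\psi(\pi)>a_1T^\infty(\pi)+\eta m$.
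- Call $\pi$ *$2$-defective* if a competitor has smaller $T^\infty$, or if a competitor $\pi'$ with equal $T^\infty$ has $\psi(\pi')<a_2T^\infty(\pi)-\eta m$.

Let $N_i(\gamma)$ count the vertices of $\gamma$ within $m$ steps, along $\gamma$, of an $i$-defective subpath.

**Proposition 6.1.** *There are $\eta,c_*>0$ and arbitrarily large $m$ with the following property. For some $i\in\{1,2\}$ and $\varepsilon>0$, uniformly in $|v-n\xi|\le\varepsilon n$, it is negligible in $n$ that a path from $0$ to $v$ has*
$$T^\infty(\gamma)\le n(\mu^\infty(\xi)+\varepsilon)\quad\text{and}\quad N_i(\gamma)\le c_*n.$$

### 6.2. Construction of a highway

The variables $(T(0,kL\xi)-kL\mu(\xi))/s_L$ are tight as $B\to\infty$. Pass to a subsequence along which they converge in law to $Z_k$, for every $k$. Define
$$I(a)=\inf_k\Big[-\frac1k\log\mathbb P(Z_k<-ak)\Big].$$
By Harris's inequality $I$ is convex, and it is nondecreasing.

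Proposition 4.3 and Lemma 5.1 give $\mathbb E(Z_k)_+=o(k)$, so $I(a)=0$ for $a<0$. For $a>0$, applying (2.1) at a scale with $g_r\le ag_L/2$ shows that $I(a)>0$. Lemma 5.2 gives $I(a)<\infty$ for $a<1/k_0$. Fix $a=1/(2k_0)$ and put $g=ag_L$. Then $I$ is continuous at $a$, and $I(a')>I(a)>0$ for $a'>a$.

Let $\theta$ and $\varepsilon_0$ be small constants, and $C_1$ a large one. They are specified in Section 6.3. Make the following choices in order.

1. Choose $\delta<10^{-3}$ with $1.2\,I((1-20\delta)a)\ge1.1\,I(a)$.
2. Choose $r=K_0L$ with $g_r/g$ small in terms of $\theta,\delta,C_1$, using Lemma 5.1.
3. Choose the integers $k$ and $\rho$ described below.
4. Choose $R=KL$ with $K$ large, and then take $B$ large.

All balls and excesses now refer to the scale $r$. Let $\Lambda\in[\theta R/9,\theta R/8]$ be a multiple of $kL$, and put
$$S=g_rR,\qquad\Delta=\frac{\theta S}{10(d+1)},\qquad G=g\Lambda,\qquad H_0=\Lambda/L.$$
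Then $C_1S$ is much smaller than $\delta G$. Also $\Delta/G\ge\delta'$ for some $\delta'>0$ that does not depend on choices 3 and 4. Lattice rounding costs $O(B)=o(s_L)$ and will be ignored.

Define the *progress* of a path with displacement $v$ by $\lambda=\lambda(v)=\ell_r(v)/\ell_r(\xi)$. Put
$$Y=T-(\mu(\xi)-g)\lambda=X+g'\lambda,\qquad\text{where }g-2g_r\le g'\le g.$$

Take $\iota>0$ smaller than $I(a)/20$ and than $\frac12[I((1+\delta'/4)a)-I(a)]$. Choose $k$ with $\mathbb P(Z_k<-ak)>e^{-k(I(a)+\iota)}$. By Lemma 4.4(c), a path realizing the corresponding event is unlikely to travel far. So for large $\rho$, the same lower bound holds for the existence of a path from $0$ to $kL\xi$ inside $\mathbf B(0,\rho r)$ with $Y\le0$.

Let $H$ be the intersection of $\Lambda/(kL)$ consecutive translates of this event. It is decreasing, and it depends only on the edges in
$$\mathcal T=\bigcup_{0\le t\le\Lambda}\mathbf B(t\xi,\rho r)\ \subset\ \mathbf B(0,\theta R/2).$$
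By Harris's inequality, $\mathbb P(H)\ge e^{-H_0(I(a)+\iota)}$. This bound does not depend on $B$.

Call a path *fast* if its endpoints lie in $\mathcal T$ and $X\le-(1-\delta)G$.

**Lemma 6.2.** *Given $H$, the following hold with probability at least $1-\varepsilon_0$.*

(H1) *Every path with endpoints in $\mathcal T$ has $Y\ge-\Delta$. Any $x,y\in\mathcal T$ with $\lambda(y-x)\ge\Lambda/2$ are joined by a path with $Y\le\Delta$.*

(H2) *Every path between points $x,y\in\mathbf B(0,3R)$ that uses no edge of $\mathcal T$ has $X\ge g_r\|y-x\|_r/(d+1)-\Delta$.*

(H3) *Any two fast paths $\pi_1,\pi_2$ have common vertices $x,y$ with $T(\pi_2[x,y])\ge\mu(\xi)\Lambda/5$.*

*Proof.* By Lemma 4.4, with probability close to one, each point of $\mathcal T$ can be reached from a nearby multiple of $kL\xi$, and can reach another, by paths with $Y\le o_K(1)G$. Indeed, the maximum over $O(K)$ balls has $L^p$ norm $O(K^{1/p})s_L$. This event is decreasing, so it remains likely given any decreasing event. On $H$ it yields the second half of (H1).

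Attaching these connections, and using Harris's inequality and the definition of $I$, we also get the following. For fixed $\vartheta>0$ and $0<a''<a'$, and large $K$,
$$\mathbb P\Big(\exists x,y\in\mathcal T:\ \lambda(y-x)\ge\vartheta\Lambda,\ \ T(x,y)\le(\mu(\xi)-a'g_L)\lambda(y-x)\Big)\le CH_0^2e^{-\vartheta H_0I(a'')}.\tag{6.1}$$

Suppose a path with endpoints in $\mathcal T$ has $Y<-\Delta$. Splicing it into the paths supplied by $H$ gives a walk between axis points near $0$ and $\Lambda\xi$ with $Y\le-\Delta/2$. This has probability at most $CH_0^2e^{-H_0I((1+\delta'/4)a)}$, which is much smaller than $\mathbb P(H)$. That proves (H1).

The event (H2) is independent of $H$. By Lemma 4.4(c), it fails with probability at most $C(R/r)^{2d}e^{-\Delta/s_r}$, which is small.

Assume (H1) and (H2). A fast path then has progress at least $(1-2\delta)\Lambda$ and $Y\le2\delta G$. Each of its subpaths with endpoints in $\mathcal T$ has $Y\le3\delta G$. By (H2), each excursion from $\mathcal T$ therefore has progress at most $5\delta\Lambda$. So $\pi_2$ can be cut at vertices of $\mathcal T$ into three parts, each with progress at least $0.3\Lambda$. The middle part has passage time at least $\mu(\xi)\Lambda/5$.

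If (H3) fails, the first or the last part is disjoint from $\pi_1$. Apply (BK) and (6.1), with $\vartheta=0.3$ and $\vartheta=0.9$, and $a'=(1-10\delta)a$. The probability is at most $CH_0^4e^{-1.1H_0I(a)}$, again much smaller than $\mathbb P(H)$. ∎

### 6.3. Proof of Proposition 6.1

Choose $\theta\le1/100$ so that $|\lambda|\le R/4$ on $\mathbf B(0,2\theta R)$. Let $Q=\mathbf B(0,\theta R)$ and $m=\lceil C_2R\rceil$. Consider the following events.

(R1) $X(x,y)\le C_1S$ whenever $x\in\mathbf B(-R\xi,2\theta R)$ and $y\in Q$, or $x\in Q$ and $y\in\mathbf B(R\xi,2\theta R)$.

(R2) Every path with $m$ edges starting in $\mathbf B(0,3R)$ has passage time greater than $10\sup_{\mathbf B(0,3R)}|\ell_r|$.

(R3) $X(x,y)\ge-S$ for all $x,y\in\mathbf B(0,3R)$.

For large constants $C_1,C_2$, each has probability at least $1-\varepsilon_0$, by Lemma 4.4 and (K). The same is true given $H$ for (R1), by Harris's inequality, and for (R2), since $B$ is large. On (R2), only paths with at most $m$ edges matter in (R1), (R3) and (H1)–(H3).

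*Step 1: choosing $i$.* Let $E_1$ be the event that $Q$ contains a fast path with at most $m$ edges, each subpath $\pi$ of which minimizes $T^\infty$ among its competitors in $Q$ and has $\psi(\pi)\le a_1T^\infty(\pi)+\eta m$. If $\mathbb P(E_1\mid H)\le1/2$, set $i=1$ and $E=H\setminus E_1$. Otherwise set $i=2$ and $E=H\cap E_1$. Then $E$ depends only on the edges in $Q$, and $\mathbb P(E\mid H)\ge1/2$.

For small $\eta$, independent of $B$, we claim that
$$\text{on }E,\text{ (R2) and (H3), every fast path in }Q\text{ has an }i\text{-defective subpath.}\tag{6.2}$$
For $i=1$ this holds by definition. For $i=2$, let $\pi_2$ be the given path, let $\pi_1$ witness $E_1$, and take $x,y$ from (H3). If $\pi_2[x,y]$ is not $2$-defective, both portions between $x$ and $y$ have the same passage time $t\ge cR$, and
$$a_2t-\eta m\le\psi(\pi_1[x,y])\le a_1t+\eta m.$$
This is impossible for small $\eta$.

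*Step 2: a penalized geodesic has many favorable sites.* Put $\kappa=m^{-2d}$ and $P(\gamma)=T(\gamma)+\kappa N_i(\gamma)$. Let $V$ be the minimum of $P$ over paths from $0$ to $v$, and select a minimizer $\gamma$ by a fixed rule. Splitting a path, or resampling $Q$, changes the penalty by $o(1)$. Joining two paths by a connector with at most $m$ edges and erasing loops increases it by at most $o(1)$. Let
$$A_n=\{V\le n(\mu^\infty(\xi)+\varepsilon+\kappa c_*)\},$$
where $\varepsilon\ll\kappa c_*$. We must show that $A_n$ is negligible. Note that $\mu^\infty(\xi)-\mu(\xi)=o(\kappa)$ by Lemma 2.2, and that $\kappa=o(g_R)$.

Let $x_j$ be the first vertex of $\gamma$ with progress at least $jR$. On $A_n$ we have $X_R(\gamma)\le3ng_R$. So by Lemma 4.5(a), $\sum_j\|x_{j+1}-x_j\|_R\le Cn$ outside a negligible event. Since $K$ is large, Proposition 5.3 gives
$$\sum_j\|x_{j+1}-x_j-R\xi\|_r\le\theta n/10.\tag{6.3}$$
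Round $x_j$ to a point $z_j$ of a maximal $\theta R$-separated subset of $\mathbb Z^d$. By (6.3), there are at most $e^{Cn/R}$ possible sequences $(z_j)$.

Call $z$ *favorable* if, after translation by $z$, two conditions hold. First, (R1)–(R3) hold. Second, when $Q$ is resampled under $\mathbb P(\cdot\mid H)$, the events (R1), (R2) and (H1)–(H3) hold with conditional probability at least $0.9$.

A site is unfavorable with probability at most $C\varepsilon_0$, and this depends only on the edges within distance $CR$. For small $\varepsilon_0$, a union bound over the sequences shows that all but a tenth of the $z_j$ are favorable, outside a negligible event. By (6.3), for at least $n/(2R)$ favorable $z_j$ we also have $x_{j\pm1}\in\mathbf B(z_j\pm R\xi,2\theta R)$.

*Step 3: planting the highway.* Fix such a site, translate it to the origin, and write $u=x_{j-1}$, $u'=x_{j+1}$. The part of $\gamma$ before $u$ avoids $Q$, by the definition of $u$. So does the part after $u'$, since a return to $Q$ would add excess at least $cR$, while (R1) offers a shortcut from $u$.

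Resample $Q$. With probability at least $0.4\,\mathbb P(H)$, the new environment satisfies $E$, (R1), (R2) and (H1)–(H3). Mark its quantities by primes. Diverting $\gamma$ along the highway gives
$$V'\le V-G+CC_1S.\tag{6.4}$$
So $A_n$ still holds, and the new minimizer $\gamma'$ meets $Q$. Let $x$ and $y$ be its first and last vertices there.

In the old environment form two paths. The first follows $\gamma'$ to $x$, connects to $u'$, and continues along $\gamma$. The second follows $\gamma$ to $u$, connects to $y$, and continues along $\gamma'$. Each costs at least $V$. Adding the two inequalities, and using (R1) and (R3), gives
$$P(\gamma'\text{ before }x)+\ell_r(y-x)+P(\gamma'\text{ after }y)\ge V-CC_1S.$$
With (6.4), this yields $X'(\gamma'[x,y])\le-G+CC_1S$. By (H2), this portion meets $\mathcal T$, and its part $\pi$ between the first and last visits to $\mathcal T$ is fast.

Moreover, $\pi$ stays in $Q$. Optimality and (H1) give $Y'(\pi)\le\Delta+1$, so every excursion of $\pi$ from $\mathcal T$ has $Y'\le3\Delta+1$. By (H2), an excursion leaving $Q$ would have $X'\ge8\Delta$. It would then have $Y'\ge X'/2\ge4\Delta$, whatever the sign of its progress.

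By (6.2), $N_i(\gamma')$ therefore counts at least $cR$ vertices in $Q$.

*Step 4: summing.* Resampling preserves the law of the environment, and each vertex lies in boundedly many of the translates of $Q$. Summing over sites gives
$$\mathbb E[N_i(\gamma);A_n]\ge4c_*n\,\mathbb P(A_n)-(\text{a negligible term}),$$
where $c_*$ is a small multiple of our lower bound for $\mathbb P(H)$.

On the other hand, $\kappa N_i(\gamma)\le V-T(0,v)$. On $A_n$, this gives $N_i\le Cn/\kappa$ always, and by (LD) it gives $N_i\le2c_*n$ outside a negligible event. Hence $A_n$ is negligible. ∎

## Chapter 7. Proofs of Main Theorems

We return to the untruncated weights.

### 7.1. Near-geodesics do no better than geodesics

**Lemma 7.1.** *Let $\delta>0$ be small and $N$ large. Outside a negligible event, the following holds for every path from $0$ to a point within $\delta n$ of $n\xi$ that has $T\le n(\mu(\xi)+\delta)$. It has at most $Cn$ edges. If it is cut into blocks of $N$ edges, with displacements $v_j$ and passage times $T_j$, then*
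$$\sum|T_j-\mu(v_j)|\le C\delta n.$$
*Under (N), also $\sum\operatorname{dist}(v_j,\mathbb R_+\xi)\le o_\delta(1)n$.*

*Proof.* The length bound is (K). By (LD) and Lemma 2.1, the negative parts of $T_j-\mu(v_j)$ sum to at most $C\delta n$. The triangle inequality for $\mu$ then bounds the positive parts. So the unit vectors $v_j/\mu(v_j)$, weighted by $\mu(v_j)$, have barycenter close to $\xi/\mu(\xi)$. Under (N) this point is extreme, by Corollary 5.4, and compactness shows that they concentrate near it. ∎

Fix $\psi\in C[0,\infty]$. For a geodesic $\gamma$, let $\Psi(\gamma)$ be the least value of $\psi$ on geodesics with the same endpoints. Suppose we replace a subpath of a geodesic by another geodesic. Any loop created has zero weight, so erasing loops only affects the zero-weight clusters of the two junctions.

Call a path with displacement $v$ *$(n,\varepsilon)$-efficient* if
$$|\gamma|\le n,\qquad T(\gamma)\le\mu(v)+\varepsilon n,\qquad\operatorname{dist}(v,\mathbb R_+\xi)\le\varepsilon n.$$
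Let $a_-$ be the largest $a$ with the following property: for every $\zeta>0$ there is $\varepsilon>0$ such that, for all large $n$,
$$\mathbb P\big(\text{some }(n,\varepsilon)\text{-efficient path from }0\text{ has }\psi(\gamma)<aT(\gamma)-\zeta n\big)\le n^{-2d^2}.$$
Let $a_+$ be the smallest $a$ with the same property for efficient geodesics and the inequality $\Psi(\gamma)>aT(\gamma)+\zeta n$. By (K), and because geodesics from $0$ to $cn\xi$ are typically efficient, both numbers are finite and $a_-\le a_+$.

**Proposition 7.2.** *Under (N), $a_-=a_+$.*

*Proof.* Otherwise apply Proposition 6.1 with $a_1=a_-$ and $a_2=a_+$. Let $\zeta$ be small in terms of $\eta$ and $c_*$.

The defining properties fail at $a_-+\zeta$ and at $a_+-\zeta$. By (K), the offending paths have displacement comparable to their allowed length, with a constant independent of $\varepsilon$. So for each $i$ and each $\varepsilon>0$, there are arbitrarily large $n$ and $v$ with $|v-n\xi|\le\varepsilon n$ for which the following has probability at least $n^{-C}$. There is a path $\gamma$ from $0$ to $v$ with $T(\gamma)\le n(\mu(\xi)+\varepsilon)$, and

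- if $i=1$, then $\psi(\gamma)<(a_1+\zeta)T(\gamma)$;
- if $i=2$, then $\gamma$ is a geodesic and $\psi(\gamma)=\Psi(\gamma)>(a_2-\zeta)T(\gamma)$.

We show that $N_i(\gamma)\le c_*n$ outside a negligible event, which is the desired contradiction.

Take $\varepsilon'$ from the definitions of $a_\pm$, with tolerance $\zeta$. Call a vertex *bad* in any of these cases: an $(N,\varepsilon')$-efficient path from it violates one of those definitions; (K) fails for a path of $CN$ edges from it; or a zero-weight cluster with more than $\sqrt N$ vertices lies within distance $N$. This event depends on the edges within distance $CN$, and has probability at most $3N^{-2d^2}$.

By Lemmas 2.1 and 7.1, for large $N$ and small $\varepsilon$, the blocks of $\gamma$ are efficient and start at vertices that are not bad, apart from blocks of total length and total passage time at most $\zeta n$. For $i=1$, each remaining block has $\psi\ge a_1T-\zeta N$. For $i=2$, minimality of $\psi(\gamma)$ gives $\psi\le a_2T+2\zeta N$ on each. Comparing with the total, in both cases
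$$\sum_{\text{blocks}}|\psi-a_iT|\le C\zeta n.$$

Now take $m\gg N/\eta$ from Proposition 6.1. Then $\gamma$ has at most $C\zeta n/(\eta m)$ edge-disjoint subpaths on which $|\psi-a_iT|\ge\eta m/2$.

A $2$-defective subpath is of this kind, by minimality, unless an endpoint has a zero-weight cluster larger than $\sqrt m$. Lemma 2.1 shows that there are $o(n/m)$ such endpoints.

A $1$-defective subpath is of this kind unless it has a faster competitor. Choose $g_0>0$ so small that two paths of at most $m$ edges from $0$ very rarely have passage times differing by a number in $(0,g_0)$. By Lemma 2.1, at most $\zeta n/m$ vertices of $\gamma$ start such a pair. Improvements on disjoint subpaths add up, so by (LD) at most $C\varepsilon n/g_0$ disjoint subpaths can be improved by $g_0$. Take $\varepsilon\le\zeta g_0/m$.

Finally, $N_i(\gamma)$ is at most $Cm$ times the maximal number of disjoint $i$-defective subpaths. So $N_i(\gamma)\le c_*n$. ∎

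### 7.2. Proofs of Theorem 1.2 and Corollary 1.4

If (N) fails, then $\mathcal K=\{(\mu(\xi)/\mathfrak b)\delta_{\mathfrak b}\}$, and Theorem A(b) suffices. Assume (N), and write $a(\psi)=a_-=a_+$.

Consider any sequence of geodesics that start within $Cn$ of the origin, have displacement $n\xi+o(n)$, and have passage time $n\mu(\xi)+o(n)$. A union bound over starting points and the Borel–Cantelli lemma show that, almost surely, all such sequences satisfy
$$\Psi(\gamma_n)/n\to a(\psi)\mu(\xi).\tag{7.1}$$

We claim that
$$a(\psi)\mu(\xi)=\min_{\nu\in\mathcal K}\langle\psi,\nu\rangle.\tag{7.2}$$
Trim a geodesic as in Theorem A(c), and replace the remaining part by a $\psi$-minimizing geodesic. By (7.1) and Theorem A(b), some $\nu\in\mathcal K$ has $\langle\psi,\nu\rangle=a(\psi)\mu(\xi)$.

Conversely, let $\nu\in\mathcal K$ and let $h>0$ be small. By Theorem A(a), with probability tending to one, some path from $0$ to $n\xi$ has
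$$T(\gamma)+h\psi(\gamma)\le n\mu(\xi)+nh\langle\psi,\nu\rangle+o(n).$$
By (K) it has at most $Cn$ edges. So it is $(Cn,Ch)$-efficient, and $\psi(\gamma)\le n\langle\psi,\nu\rangle+o(n)$. Letting $h\to0$ in the definition of $a_-$ proves (7.2).

Let $\bar{\mathcal K}$ be the closed convex hull of $\mathcal K$ among measures on $[0,\infty]$. It is compact, since (7.2) with $\psi=-1$ bounds the masses. By Mazur's differentiability theorem, a countable dense set of functions $\psi$ have a unique minimizer $\nu_\psi$ over $\bar{\mathcal K}$. Convex combinations of these minimizers are dense in $\bar{\mathcal K}$, by the Hahn–Banach theorem.

Along the geodesics in (7.1), every limit of the empirical measures lies in $\bar{\mathcal K}$, by (7.2). If the geodesics minimize $\psi$, the limit must therefore be $\nu_\psi$.

Now take a convex combination $\sum_j\theta_j\nu_{\psi_j}$. Cut a trimmed geodesic into parts with passage times $\theta_jn\mu(\xi)+o(n)$. This is possible because (LD), applied on both sides of an edge, shows that no edge carries weight of order $n$. By (LD) and Corollary 5.4, the parts have displacements $\theta_jn\xi+o(n)$.

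Replace the $j$th part by a $\psi_j$-minimizing geodesic, restore the ends, and erase the $o(n)$ edges in loops. The resulting geodesics have empirical measures converging to the chosen combination.

A diagonal argument realizes every element of $\bar{\mathcal K}$. Theorem A(b) then gives $\bar{\mathcal K}=\mathcal K$, which proves Theorem 1.2. Corollary 1.4 follows by taking total masses. ∎

### 7.3. Ties, and the remaining proofs

The last lemma is a modification argument in the manner of [7, 14, 19].

**Lemma 7.3.** *If $\xi$ is not degenerate, then (N) holds. If moreover $\sum k_it_i=0$ is a nontrivial integer relation among distinct positive atoms, then two elements of $\mathcal K$ differ by a nonzero multiple of $\sum k_i\delta_{t_i}$.*

*Proof.* Let $M\in(\mathfrak b,\infty]$ be the essential supremum of $\mathcal L$.

*Gadgets.* For the first claim, a *gadget* is a single edge with weight at least a fixed $b'\in(\mathfrak b,M)$.

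For the second, rescale the relation so that $\sum k_i=2j\ge0$, and let $t_1$ be its smallest atom. A gadget joins $0$ to $w\mathbf e_1$ by two rectangular arches, one of height $h+j$ and one of depth $h$. For each $i$, the horizontal part of the upper arch has $k_i^+$ designated edges of weight $t_i$, and that of the lower arch has $k_i^-$. All other edges of the arches have weight $t_1$. The two arches have equal passage time.

Suppose $M<\infty$. Insert this gadget in a line of weights $\mathfrak b$, and give all other edges weight $M$. If $h$ and then $w$ are large, every optimal path along the line across the gadget follows an arch. Indeed, a path avoiding both horizontal parts pays $wM$, and a path using both has $2h$ extra vertical edges. A path using only one costs at least as much as that arch, column by column and row by row, with equality only for the arch. The conclusion survives small changes of the weights $\mathfrak b$ and $M$.

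*Boxes with slack.* By separation and compactness, there is a linear $\varphi$ with $\varphi(\xi)=\mu(\xi)$ and
$$\varphi(v)\le(1-c)\mu(v)+C\big(\mu(v)-\mathfrak b\|v\|_1\big)\qquad\text{for all }v.$$
Sum this over the blocks of a geodesic from $0$ to $n\xi$. By Lemma 7.1, with high probability at least $cn/N$ blocks have $T_j\ge\mathfrak b\|v_j\|_1+\delta N$, where $\delta>0$ does not depend on the large integer $N$.

Each such block lies in a box of side $4N$ from a fixed grid. Let $u$ be the vertex just before the geodesic first enters that box, and $v$ the vertex just after it last leaves. Then $T(u,v)\ge\mathfrak b\|u-v\|_1+\delta N$. There are at least $c_Nn$ such boxes.

*Modification.* Draw a self-avoiding *track* from $u$ to $v$. It enters the box to a large constant depth $D$, follows at most $d$ straight segments monotonically, and exits. Insert gadgets along the segments at spacing $\delta'N$, away from their ends. If $M=\infty$ and there is no room, add a bounded detour containing one.

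Resample the edges touching the box. Require the gadgets to have their weights, and the other track edges to be very close to $\mathfrak b$. Require the remaining edges to be *raised*. This means very close to $M$ if $M<\infty$, and larger than the old total weight of the box otherwise. By Lemma 2.1 that total is at most $C_N$ for most of our boxes, so the requirement has probability at least $c_N$. For large $N$, the passage time from $0$ to $n\xi$ drops by $\delta N/2$.

If $M=\infty$, a new geodesic uses the track and no raised edge, so it crosses a gadget.

If $M<\infty$, a new geodesic contains at least $\delta N/(3M)$ track edges. For small $\delta'$, it visits two different stretches lying between consecutive gadgets. Between these visits, its passage time exceeds $\mathfrak b$ times the $\ell^1$ distance by at most $C(\delta')$, since the track is a competitor. So it uses at most $C(\delta')$ raised edges there. For large $D$ and $N$, it must run along a segment across a gadget. It then follows an arch or, for the first claim, uses an edge of weight at least $b'$.

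Sum over boxes. The modification preserves the event $\{T(0,n\xi)\le2n\mu(\xi)\}$, on which (K) bounds the length by $Cn$. So with probability bounded below, a geodesic selected by a fixed rule crosses $c_Nn$ disjoint gadgets. Theorem A(b) gives the first claim. Using all the upper arches, and then all the lower arches, gives the second. ∎

*Proof of Theorem 1.5.* Combine Lemma 7.3 with Corollary 5.4. ∎

*Proof of Theorem 1.3.* Suppose $\xi$ is degenerate. If (N) held, then $\xi/\mu(\xi)$ would be extreme, and so would belong to $\mathcal C$. Every $\nu\in\mathcal K$ would then have first moment $\mathfrak b\|\xi\|_1$ and, by Theorem 1.2, mass at least $\|\xi\|_1$. This contradicts (N). So $\mathcal K$ is a single point, and Theorem A(b) gives convergence.

Suppose the positive atoms are linearly independent over $\mathbb Q$. Almost surely, two geodesics with the same endpoints contain the same edges with non-atomic weights. They therefore contain equally many edges with each positive atomic weight. By Theorem 1.2, all elements of $\mathcal K$ agree on $(0,\infty)$. Theorem A(b) gives convergence for both finite and infinite geodesics.

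In the remaining case, Lemma 7.3 provides $\nu,\nu'\in\mathcal K$ that differ on $(0,\infty)$. They have the same first moment, so their normalized restrictions differ as well. By Theorem 1.2 and Theorem A(b), both normalized restrictions are limits along geodesics. The answer to Question 1.1 is therefore no. ∎

## List of Symbols

| Notation | Section | Description |
|---|---|---|
| $\mathfrak b$, $\mathcal C$ | 1.1 | least weight; percolation cone on the limit shape |
| $\nu_\gamma$, $\mathcal K$ | 1.2 | empirical measure; pushforwards of minimizers |
| $\alpha_s$ | 2 | norm governing $\mathbb Ee^{-T/s}$ |
| $s_r$, $g_r$ | 4.1, 5.1 | unit of passage time at length $r$; $s_r/r$ |
| $\ell_r$, $\lVert\cdot\rVert_r$, $X_r$ | 4.1 | functional, norm and excess at scale $r$ |
| $B$, $L$ | 2, 5.1 | truncation level; base scale |
| $H$, $\mathcal T$, $G$ | 6.2 | highway event, its region and its gain |
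| $\Psi$, $a_\pm$ | 7.1 | least $\psi$-sum over geodesics; extremal averages |
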